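\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Just infinite pro-$p$ groups with identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{pro-$p$ groups, just infinite groups, group laws, PI-algebras, expanders}
\subjclass[2020]{Primary: 20E18, 20E10, 20E26, 16R99}

\begin{abstract}
We prove that a just infinite pro-$p$ group that satisfies a nontrivial pro-$p$ identity, even if only with positive probability, is linear over $\Zp$ or over $\Fp[[t]]$. We deduce that an infinite finitely generated residually finite group with a law has a subgroup of finite index that maps onto $\mathbb Z$, and that finite groups with a common law do not form expanders.
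\end{abstract}
\maketitle

\section{Introduction}

In 1948 I. Kaplansky \cite{Ka} proved that a primitive algebra with a polynomial identity (a PI-algebra) is finite dimensional over its center. Thus an identity forces an algebra to have matrix representations. This explains why Burnside-type problems have positive solutions for PI-algebras.

For pro-$p$ groups the Burnside-type theorems have been known without a structure theorem behind them. E. Zelmanov solved the Restricted Burnside Problem \cite{Z1,Z2}. In \cite{Z} he proved that a pro-$p$ group with an identity is finite if it has a dense finitely generated \emph{torsion} subgroup. Recently D. Peng and J. Yang \cite{PY} adapted that method to show that compact torsion groups have finite exponent. In this paper we drop the torsion hypothesis and prove the structure theorem.

Let $w(x_1,\dots,x_r)\ne1$ be an element of the free pro-$p$ group. We call $w$ a \underline{probabilistic identity} of a pro-$p$ group $G$ if the set of solutions of the equation $w=1$ in $G^r$ has positive Haar measure. Pro-$p$ identities, ordinary laws and identities on cosets of open subgroups are special cases.

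An infinite pro-$p$ group is \underline{just infinite} if all its nontrivial closed normal subgroups are open. Every infinite finitely generated pro-$p$ group has a just infinite quotient.

\begin{theorem}\label{T1}
A just infinite pro-$p$ group with a probabilistic identity is isomorphic to a closed subgroup of $\GL_n(\Zp)$ or of $\GL_n(\Fp[[t]])$ for some $n$.
\end{theorem}

So every infinite finitely generated pro-$p$ group with an identity has an infinite linear image. Since finitely generated linear torsion groups are finite, this contains \cite[Theorem 1.3]{Z}. To our knowledge the expectation that just infinite groups with a pro-$p$ identity are linear is due to Zelmanov; for background see \cite{Sh,Z3}.

\begin{remark*}
Both rings are needed: for odd $p$ the first congruence subgroups of $\mathrm{SL}_2(\Zp)$ and $\mathrm{SL}_2(\Fp[[t]])$ satisfy pro-$p$ identities (A. N. Zubkov \cite{Zu}, see also \cite{BZ}). It would not be enough to assume that the graded Lie algebra of the group satisfies an identity, as the Nottingham group shows.
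\end{remark*}

For words in the discrete free group we get an alternative of Tits type.

\begin{theorem}\label{T2}
Let $G$ be an infinite finitely generated pro-$p$ group. Then either an open subgroup of $G$ maps onto $\Zp$, or for every $r$ almost all $r$-tuples of elements of $G$ freely generate a discrete free group.
\end{theorem}

Probabilistic Tits alternatives were known for finitely generated linear groups (M. Larsen and A. Shalev \cite{LS}), and for analytic groups and certain free constructions \cite{KOTVW}.

Together with the bounds of \cite{FLP,LP} on normal series of finite groups with a law, and the classification of finite simple groups, Theorem \ref{T2} gives the following two results.

\begin{theorem}\label{T3}
An infinite finitely generated residually finite group that satisfies a nontrivial law has a subgroup of finite index that maps onto $\mathbb Z$. In particular, it has neither property $(T)$ nor property $(\tau)$.
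\end{theorem}

\begin{theorem}\label{T4}
Fix a nontrivial law, an integer $d$ and a function $\phi:\mathbb N\to\mathbb N$. There are only finitely many $d$-generated finite groups $G$ that satisfy this law and in which $|H/[H,H]|\le\phi(|G:H|)$ for all subgroups $H$. Consequently, Cayley graphs of bounded degree of finite groups with a common law never form a family of expanders.
\end{theorem}

The Restricted Burnside Problem is the case of the law $x^n=1$, where the condition on abelianizations holds automatically. Y. de Cornulier and A. Mann \cite{CM} asked whether a residually finite group with a law must be amenable (see \cite[Problems 20.42, 20.43]{Kou}). We do not answer this question, but Theorems \ref{T3} and \ref{T4} show that neither Kazhdan groups nor expanding Cayley graphs can give a counterexample.

The starting point of the proof is an idea from \cite[Lemma 6.1]{Z}: an identity of minimal degree allows one to move a Lie element to within a bounded distance of the left end of a product. We read this as finite generation of a bimodule, and we study the endomorphisms of that bimodule. No theorem of \cite{Z,Z1,Z2} is used in the proof of Theorem \ref{T1}.

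\section{The case of Lie algebras}

We first show the mechanism in the graded case. Only Lemma \ref{L:comm} will be needed later. Associative algebras have a unit, and
\[\St_q(x_1,\dots,x_q)=\sum_{\sigma\in S_q}\operatorname{sgn}(\sigma)\,x_{\sigma(1)}\cdots x_{\sigma(q)}\]
is the standard polynomial.

\begin{lemma}\label{L:comm}
Let $W$ be a bimodule over an algebra $R$ and let $S$ be an algebra of bimodule endomorphisms of $W$. Let $e_1,\dots,e_q\in S$ and let $T$ be the ideal of $S$ generated by $\St_q(e_1,\dots,e_q)$. If $x_1,\dots,x_q\in R$ and $\sum_i x_ie_i(u)=0$ for all $u\in W$, then $x_iTW=0$ for every $i$.
\end{lemma}
\begin{proof}
View the $x_i$ as operators of left multiplication. They commute with $S$, and $\St_q$ is alternating. Hence
\[x_1\St_q(e_1,\dots,e_q)=\St_q\Big(\sum_i x_ie_i,e_2,\dots,e_q\Big)=0,\]
and so $x_1T=0$. The other indices are treated in the same way.
\end{proof}

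\begin{proposition}\label{P:Lie}
Let $L=\bigoplus_{i\ge1}L_i$ be a finitely generated infinite dimensional graded Lie algebra over a field. If $L$ satisfies a polynomial identity, then the associative algebra generated by $\ad(L)$ has an infinite dimensional graded homomorphic image that is a PI-algebra.
\end{proposition}
\begin{proof}
The algebra generated by $\ad(L)$ is finitely generated and infinite dimensional. By Zorn's Lemma it has an infinite dimensional graded image $A$ in which all nonzero graded ideals have finite codimension. Let $A_+$ be the positive part of $A$ and let $\bar L\subseteq A_+$ be the image of $L$. If $\dim\bar L<\infty$, then a nonzero element $z\in\bar L$ of top degree is central. Then $A$ is a finite module over the polynomials in $z$, and we are done. Assume that $\dim\bar L=\infty$.

Linear maps $\bar L\to A$ form an $A$-bimodule. Let $\Omega$ be the subbimodule generated by the inclusion $y:\bar L\to A$. It is graded. For $b\in\bar L$ we have $y\circ\ad(b)=by-yb$. So the algebra $S$ of operators on $\bar L$ generated by $\ad(\bar L)$ acts on $\Omega$, through composition, by bimodule endomorphisms.

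The graded left ideal $J=\{a\in A\mid ay\in\Omega A_+\}$ is two-sided, because $(ay)\circ\ad(b)=aby-ayb$. Choose a nonzero multilinear associative polynomial $\sum_{i=1}^k\varphi_ix_i$ of minimal degree that vanishes on $\bar L$, with $\varphi_k\ne0$. Substituting $x_k=y$ we see that $J$ contains all values of $\varphi_k$ on $\bar L$. So $J\ne0$ and $\dim\Omega/\Omega A_+<\infty$. Therefore $\Omega=u_1A+\dots+u_sA$ with homogeneous $u_j$.

Let $h(n)=\dim A_{\le n}$. If $0\ne b\in\bar L$ is homogeneous of degree $D$, then the ideal $AbA=\sum_ju_j(b)A$ has finite codimension. Hence $h(n)\le\mathrm{const}+s\,h(n-D)$. Since $D$ can be arbitrarily large, $h$ grows subexponentially.

Let $q=s^2+1$ and let $e_1,\dots,e_q\in S$ be homogeneous. The image of the map
\[(A_{\le n})^q\to\Omega^s,\qquad (x_i)\mapsto\Big(\sum_ix_i(u_j\circ e_i)\Big)_{1\le j\le s},\]
has dimension at most $s^2h(n+c)$, where $c$ does not depend on $n$. By subexponential growth this map has a nonzero kernel for some $n$. Put $e=\St_q(e_1,\dots,e_q)$. By Lemma \ref{L:comm} there is $x\ne0$ with $xA\,e(b)=0$ for all $b\in\bar L$. We may take $x$ homogeneous. Two nonzero graded ideals of $A$ have nonzero product, so $e=0$. Thus $S$ satisfies $\St_q=0$. It is infinite dimensional because $\bar L$ is, and so it is the required image.
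\end{proof}

\begin{remark*}
If all commutators in the generators of $L$ are ad-nilpotent, then every PI image as above is finite dimensional, as in the last paragraph of the proof of \cite[Theorem 1.1]{Z}. Since that theorem reduces at once to the graded case, we obtain a proof of it without sandwiches or Jordan algebras.
\end{remark*}

\section{Quotients of the group algebra}

From now on $G$ is a finitely generated pro-$p$ group. Subgroups of pro-$p$ groups and ideals of profinite algebras are taken closed, and homomorphisms between them are continuous. We write $k^g=g^{-1}kg$ and $[k,g]=k^{-1}k^g$. Long commutators are left normed, $\gamma_n=\gamma_n(G)$ is the lower central series, and $\Phi$ denotes the Frattini subgroup. Our general references are \cite{DDMS} and \cite{MR}.

Let $\Lambda=\Fp[[G]]$. For a subgroup $U$ let $I(U)$ be the augmentation ideal of $\Fp[[U]]$, and put $I=I(G)$. For a nonzero quotient $R=\Lambda/P$ we use the following notation:
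\begin{itemize}
\item $\m$ is the image of $I$, and $\gr R=\bigoplus_{n\ge0}\m^n/\m^{n+1}$;
\item for a normal subgroup $N$, the ideal $\fa_N$ is the image of $I(N)\Lambda$, and $v(N)=\sup\{n\mid\fa_N\subseteq\m^n\}$.
\end{itemize}
Note that $v(\gamma_n)\ge n$.

The algebra $R$ is \underline{just infinite} if it is infinite and all its nonzero ideals are open. Such an algebra is prime, since $\m$ is not nilpotent. If an ideal $J$ satisfies $I^n\subseteq J+I^{n+1}$, then $I^n\subseteq J$. Hence a set that generates an open ideal has a finite subset that generates an open ideal. By Zorn's Lemma every infinite quotient of $\Lambda$ therefore has a just infinite quotient.

We will work under the assumption
\begin{equation}\label{star}\tag{$*$}
\text{every homomorphism } G\to\GL_n(\Fp[[t]]),\ n\ge1,\text{ has finite image.}
\end{equation}
Inducing representations shows that \eqref{star} passes to open subgroups. Since $\Zp$ embeds in $\GL_1(\Fp[[t]])$, it implies that $\gamma_n(U)$ is open for every open subgroup $U$ and every $n$.

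\begin{lemma}\label{L:PI}
If $G$ satisfies \eqref{star}, then every quotient of $\Lambda$ that satisfies a standard identity is finite.
\end{lemma}
\begin{proof}
Otherwise there is a just infinite such quotient $R$. A nonzero ideal of a prime PI-algebra contains a nonzero central element \cite{Row}, so we can choose a central element $0\ne z\in\m$. It is not a zero divisor, and $R/zR$ is finite. Hence $R$ is a free module of finite rank over $\Fp[[z]]$. Left multiplication is a representation of $G$ on this module. Its image is infinite, because the image of $G$ spans a dense subspace of $R$. This contradicts \eqref{star}.
\end{proof}

\begin{lemma}\label{L:noeth}
If $v(\gamma_n)>n$ for some $n$, then $\gr R$ and $R$ are left and right Noetherian.
\end{lemma}
\begin{proof}
The Lie commutator of the classes of $g_1-1,\dots,g_n-1$ in $\m/\m^2$ is the class of $[g_1,\dots,g_n]-1$ in $\m^n/\m^{n+1}$, which is zero. So $\m/\m^2$ generates a nilpotent, hence finite dimensional, Lie algebra, and $\gr R$ is an image of its universal enveloping algebra. Thus $\gr R$ is Noetherian. So is $R$, since it is complete.
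\end{proof}

If $R$ is Noetherian, then all its abstract ideals are closed.

Here is an \textbf{overview} of the proof of Theorem \ref{T1}. We assume \eqref{star} and have to show that $G$ has finite rank. In Section \ref{S:bim} we show that $G$ acts almost trivially on any bimodule that is finitely generated on both sides. In Section \ref{S:lin} we construct such bimodules by linearizing an identity. This yields a quotient $R$ in which $v(\gamma_n)$ grows exponentially, as it does for $p$-adic analytic groups. In Section \ref{S:perm} we show that such an $R$ acts on arbitrarily large transitive permutation modules. These modules allow us, in Section \ref{S:end}, to return from $R$ to $G$.

\section{Bimodules}\label{S:bim}

In this section $G$ satisfies \eqref{star} and $R$ is a quotient of $\Lambda$. A \underline{$G$-bimodule} of size $s$ is a profinite $R$-bimodule $W$, generated by $s$ elements as a left module and by $s$ elements as a right module, together with a continuous action $\tau$ of $G$ by bimodule automorphisms. The action extends to $\Lambda$. We put $S=\tau(\Lambda)$.

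Let $q=2s^2$. By Lemma \ref{L:PI} the values of $\St_q$ on $\Lambda$ generate an open ideal. So there are finitely many values $c_1,\dots,c_b$ that generate an ideal containing some power $I^a$. The number $\kappa=ab$ depends only on $G$ and $s$. Let $T_i=S\tau(c_i)S$.

\begin{lemma}\label{L:fin}
Let $W$ be a finite $G$-bimodule of size $s$. If $2^j>s\dim W$, then $\tau(I^{\kappa j})W=0$.
\end{lemma}
\begin{proof}
Since $\tau(I^a)\subseteq T_1+\dots+T_b$, it is enough to prove that $T^jW=0$ for the ideal $T$ of $S$ generated by a single element $\St_q(e_1,\dots,e_q)$.

For $n\ge0$ put
\[W_n=W/\{u\mid T^nu=0\},\qquad B_n=\{x\in R\mid xT^nW=0\},\]
and let $d_n=\dim R/B_n$. Then $W_n$ is a $G$-bimodule of size $s$ with left annihilator $B_n$. Using the left generators we get $\dim W_n\le sd_n$. Using the right generators we see that the space of right module endomorphisms of $W_n$ has dimension at most $s\dim W_n\le s^2d_n$.

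Map $R^q$ to this space by $(x_i)\mapsto\sum x_ie_i$. By Lemma \ref{L:comm}, applied to $W_n$, all coordinates of an element of the kernel lie in $B_{n+1}$. Hence $qd_{n+1}\le s^2d_n$, that is, $d_{n+1}\le d_n/2$.

The algebra $R/B_0$ embeds in the algebra of right module endomorphisms of $W$, so $d_0\le s\dim W$. Therefore $d_j=0$ and $T^jW=0$.
\end{proof}

\begin{lemma}\label{L:inf}
Let $R$ be just infinite and Noetherian and let $W$ be a $G$-bimodule of size $s$. Then $\tau(I^n)W=0$ for some $n$.
\end{lemma}
\begin{proof}
Let $T$ and $e_1,\dots,e_q$ be as in the previous proof, and let $u_1,\dots,u_s$ be right generators of $W$. Consider the homomorphism of left modules
\[R^q\to W^s,\qquad (x_i)\mapsto\Big(\sum_ix_ie_i(u_j)\Big)_{1\le j\le s}.\]
The left module $W^s$ is an image of $R^{s^2}$. If our map were injective, it would lift to an embedding $R^{2s^2}\to R^{s^2}$, which is impossible over a Noetherian ring. So by Lemma \ref{L:comm} the left annihilator of the subbimodule $TW$ is nonzero, and hence open. Since $TW$ is a finitely generated left module, it is finite.

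It follows that $\tau(I^a)W$ lies in the finite $\Lambda$-module $T_1W+\dots+T_bW$. This module is annihilated by a power of $I$.
\end{proof}

\section{Linearization of the identity}\label{S:lin}

In this section $G$ is a just infinite pro-$p$ group that satisfies \eqref{star} and has a probabilistic identity $w(x_1,\dots,x_r)$. Recall that just infinite pro-$p$ groups are finitely generated. Let $\mu$ be the Haar measure on $G^r$.

The completed group algebra of the free pro-$p$ group is the power series algebra $\mathcal F=\Fp\langle\langle X_1,\dots,X_r\rangle\rangle$, where $x_i=1+X_i$. The \underline{order} of a nonzero series is the least degree of its monomials. Choose $0\ne f\in\mathcal F$ of minimal order such that for some infinite quotient $R=\Lambda/P$ the closed set
\[Z=\{\bg\in G^r\mid f(\bg)\in P\}\]
has positive measure. Such series exist: take $w-1$ and $P=0$. Enlarging $P$, we assume that $R$ is just infinite. We fix $f$, $R$ and $Z$.

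The series $f$ has no constant term, since otherwise its values would be invertible. Write
\[f=\sum_if_iX_i=\sum_iX_if_i'.\]
Some $f_i$ and some $f_i'$ have smaller order than $f$. Minimality gives:

\smallskip
\noindent(M) \emph{If $Y\subseteq G^r$ has positive measure, then the elements $f_i(\bg)$, where $\bg\in Y$ and $1\le i\le r$, generate an open ideal of $\Lambda$. So do the elements $f'_i(\bg)$.}
\smallskip

Let $E=\Lambda\widehat\otimes\Lambda$ be the free profinite $\Lambda$-bimodule on one generator $y$. The group $G$ acts on $E$ by the bimodule automorphisms $\tau_g:y\mapsto g^{-1}yg$. For an open normal subgroup $N$ and $k\in N$, let $u\mapsto u(k)$ be the bimodule homomorphism $E\to\fa_N/\fa_N^2$ that sends $y$ to $k-1$. We have
\begin{equation}\label{ev}
u(kk')=u(k)+u(k'),\qquad ((\tau_g-1)u)(k)=u([k,g]).
\end{equation}

\begin{proposition}\label{P:Omega}
Every sequence of open normal subgroups of $G$ that tends to $1$ has a subsequence $\mathcal N$ with the following property. Let
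\[E_0=\{u\in E\mid u(k)=0\text{ in }\fa_N/\fa_N^2\text{ for all }N\in\mathcal N,\ k\in N\}.\]
Then $\Omega=E/E_0$ is a $G$-bimodule over $R$ of some finite size.
\end{proposition}
\begin{proof}
Fix $\bg=(g_1,\dots,g_r)$ and view $E$ as an $\mathcal F$-bimodule through $x_j\mapsto g_j$. Let $D_i:\mathcal F\to E$ be the continuous derivation with $D_i(x_j)=\delta_{ij}yg_i$, and put $u_{i,\bg}=D_i(f)$. By the Leibniz rule
\begin{equation}\label{fox}
u_{i,\bg}\equiv f_i(\bg)y\pmod{EI},\qquad u_{i,\bg}\equiv yg_if'_i(\bg)\pmod{IE}.
\end{equation}
For $k_1,\dots,k_r\in N$ we have, in $R/\fa_N^2$,
\begin{equation}\label{taylor}
f(k_1g_1,\dots,k_rg_r)=f(\bg)+\sum_iu_{i,\bg}(k_i).
\end{equation}
Indeed, as functions of $f$ both sides are continuous homomorphisms $\mathcal F\to R/\fa_N^2$, and they agree on the $x_j$.

Call a tuple $\bg\in Z$ \underline{$N$-good} if $u_{i,\bg}(k)=0$ for all $i$ and all $k\in N$. By \eqref{ev} the sum in \eqref{taylor} is a homomorphism $N^r\to\fa_N/\fa_N^2$. It vanishes whenever $\bg$ and $(k_1g_1,\dots,k_rg_r)$ both lie in $Z$. So if $\bg\in Z$ is not $N$-good, then $Z$ occupies at most half of the coset $N^r\bg$. Hence the tuples of $Z$ that are not $N$-good have total measure at most $\mu(N^rZ\setminus Z)$.

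Since $Z$ is closed, this measure tends to $0$ as $N$ tends to $1$. Choose $\mathcal N$ so that $\sum_{N\in\mathcal N}\mu(N^rZ\setminus Z)<\mu(Z)$. Then the set $Y$ of tuples that are $N$-good for all $N\in\mathcal N$ has positive measure.

The closed subbimodule $E_0$ is $\tau$-invariant. It contains $PE+EP$ and all $u_{i,\bg}$ with $\bg\in Y$. Identify $E/EI$ with $\Lambda$ by $\lambda y\mapsto\lambda$. Then $\tau_g$ becomes right multiplication by $g^{-1}$, so the image of $E_0$ is a \emph{two-sided} ideal of $\Lambda$. By \eqref{fox} and (M) this ideal is open. Thus $\Omega/\Omega\m$ is finite, and $\Omega$ is a finitely generated right module by Nakayama's Lemma. The same argument with $E/IE$ shows that $\Omega$ is a finitely generated left module.
\end{proof}

Let $h(n)=\dim R/\m^n$.

\begin{lemma}\label{L:growth}
$\log h(n)=o(n)$.
\end{lemma}
\begin{proof}
Choose a sequence of nonidentity elements of $G$ that tends to $1$. Their normal closures are open and tend to $1$. Apply Proposition \ref{P:Omega} to them, and let $s$ be the size of $\Omega$.

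If $N\in\mathcal N$ is the normal closure of $k$, then $u\mapsto u(k)$ maps $\Omega$ onto $\fa_N/\fa_N^2$. Since $\fa_N^2\subseteq\fa_N\m$, the right ideal $\fa_N$ is generated by $s$ elements. They lie in $\m^D$, where $D=v(N)$. Hence
\[h(n)\le|G:N|+s\,h(n-D)\qquad\text{for }n>D,\]
and $\limsup h(n)^{1/n}\le s^{1/D}$. Here $s$ is fixed, while $D$ is arbitrarily large.
\end{proof}

\begin{lemma}\label{L:Rnoeth}
The algebra $R$ is Noetherian.
\end{lemma}
\begin{proof}
Apply Proposition \ref{P:Omega} to the sequence $\gamma_m$, and let $s$ be the size of $\Omega$. The $G$-bimodule $\Omega/\Omega\m^n$ has size $s$ and dimension at most $sh(n)$. By Lemmas \ref{L:fin} and \ref{L:growth}, for a sufficiently large $n$ there is $\ell<n$ with $\tau(I^\ell)\Omega\subseteq\Omega\m^n$.

Choose $N=\gamma_m\in\mathcal N$ with $m\ge n$, and evaluate $(\tau_{g_1}-1)\cdots(\tau_{g_\ell}-1)y$ at $k\in N$. By \eqref{ev} we get, for all $g_1,\dots,g_\ell\in G$,
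\[[k,g_1,\dots,g_\ell]-1\in\fa_N\m^n+\fa_N^2\subseteq\m^{m+n}.\]
So $v(\gamma_{m+\ell})\ge m+n>m+\ell$, and Lemma \ref{L:noeth} applies.
\end{proof}

\begin{proposition}\label{P:central}
There is an open normal subgroup $H$ of $G$ such that
\begin{equation}\label{cent}
\fa_{[N,H]}\subseteq\fa_N^2
\end{equation}
for every open normal subgroup $N$ of $G$ contained in $H$. Moreover, $v(\gamma_n)/n\to\infty$.
\end{proposition}
\begin{proof}
If there is no such $H$, then for every $j$ there is an open normal subgroup $N_j\le\gamma_j$ with $\fa_{[N_j,\gamma_j]}\not\subseteq\fa_{N_j}^2$. Apply Proposition \ref{P:Omega} to the sequence $N_j$. By Lemmas \ref{L:Rnoeth} and \ref{L:inf} the subgroup $\gamma_j$ acts trivially on $\Omega$ for all large $j$. If in addition $N_j\in\mathcal N$, then \eqref{ev} gives $[k,g]-1\in\fa_{N_j}^2$ for all $k\in N_j$, $g\in\gamma_j$. This is a contradiction.

Let $e=|G:H|$ and let $N=\gamma_n\le H$. The group $N/[N,H]\Phi(N)$ is a module over $\Fp[G/H]$, and the $e$-th power of the augmentation ideal of this algebra is zero. So $\gamma_{n+e}\le[N,H]\Phi(N)$. Since $\fa_{\Phi(N)}\subseteq\fa_N^2$, we obtain $v(\gamma_{n+e})\ge2v(\gamma_n)$, which finishes the proof.
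\end{proof}

\section{Permutation modules}\label{S:perm}

In this section $G$ is an arbitrary finitely generated pro-$p$ group that satisfies \eqref{star}, and $R=\Lambda/P$ is a just infinite quotient such that
\begin{equation}\label{super}
v(\gamma_n)/n\to\infty.
\end{equation}
By Lemma \ref{L:noeth} both $R$ and $\gr R$ are Noetherian. By Goldie's theorem $R$ has a simple Artinian ring of fractions $Q$. Let $C$ be the center of $Q$.

Our aim is to show that $P$ is induced from a proper subgroup. The use, for this purpose, of derivations that come from conjugation by elements close to $1$ follows the work of K. Ardakov, F. Wei and J. J. Zhang on Iwasawa algebras \cite{AWZ,A}. For discrete just infinite algebras, results related to the next lemma can be found in \cite{BFP}.

\begin{lemma}\label{L:center}
The field $C$ is algebraic over $\Fp$.
\end{lemma}
\begin{proof}
Let $z\in C$ be transcendental. Suppose that
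\[1=\sum_{i=0}^ma_iz^i=\sum_{i=0}^nb_iz^{-i},\qquad a_i,b_i\in\m,\]
with $m+n$ minimal and, say, $m\ge n$. As $1-b_0$ is invertible in $R$, the second relation gives $z^n\in\sum_{0\le i<n}\m z^i$. This allows us to decrease $m$, a contradiction. So, replacing $z$ by $z^{-1}$ if necessary, we may assume that the ring $B=R[z]$ satisfies $\m B\ne B$. Now $B/\m B$ is a nonzero image of $\Fp[z]$. Hence some nonzero $t\in\Fp[z]$ is not invertible in $B$.

The ring $B$ is Noetherian. Since $R\subseteq B\subseteq Q$, every nonzero ideal of $B$ has nonzero intersection with $R$. In particular, the image of $R$ in $B/tB$ is finite. The image of $z$ is central and algebraic over $\Fp$, so $B/tB$ is finite.

The ideal $J=\bigcap_jt^jB$ satisfies $t^{-1}J=J$. If $J\ne0$, then it contains a regular element $c$ of the prime Noetherian ring $R$. The ascending chain $t^{-j}B$ then lies in the Noetherian right module $c^{-1}B$. It stabilizes, and so $t^{-1}\in B$, a contradiction.

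Thus $J=0$ and $R$ embeds in $\varprojlim B/t^jB$. This ring is a finite module over its central subring $\Fp[[t]]$, so it satisfies a standard identity. This contradicts Lemma \ref{L:PI}.
\end{proof}

Let $g_1,\dots,g_d$ be a minimal generating set of $G$ and let $\alpha_i:G\to\Fp$ be the homomorphisms with $\alpha_i(g_j)=\delta_{ij}$. The rule $\partial_i(g)=\alpha_i(g)g$ defines continuous derivations $\partial_i$ of $\Lambda$. They commute, and $\partial_i^p=\partial_i$. Let $M$ be the image in $R^d$ of the set
\[\{(\partial_1\rho,\dots,\partial_d\rho)\mid\rho\in P\}.\]
By the Leibniz rule $M$ is a subbimodule.

\begin{lemma}\label{L:codim}
The subbimodule $M$ has infinite codimension in $R^d$.
\end{lemma}
\begin{proof}
Otherwise $M\supseteq\m^c\times\dots\times\m^c$ for some $c$. The numbers $v(\gamma_n)$ are finite, since $\gamma_n$ is open and $R$ is infinite. By \eqref{super} there are arbitrarily large $n$ with $v(\gamma_{n+1})>v(\gamma_n)+c$. Take such an $n$ with $b=v(\gamma_n)>c$, and put $\bar R=R/\m^{b+c+1}$. Then $k\mapsto k-1$ is a homomorphism from $\gamma_n/\gamma_{n+1}$ to the additive group of $\bar R$.

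The commutators $[g_i,a]$, $a\in\gamma_{n-1}$, generate $\gamma_n$ modulo $\gamma_{n+1}$. So we can choose $a$ such that one of the elements $\beta_i=[g_i,a]-1$, say $\beta_1$, lies in $\m^b\setminus\m^{b+1}$. The map $g\mapsto[g,a]$ is a homomorphism $G\to\gamma_n/\gamma_{n+1}$. Hence in $\bar R$ we have
\[a^{-1}ga-g=g([g,a]-1)=\sum_i\alpha_i(g)g\beta_i.\]
By linearity and continuity, $a^{-1}\rho a-\rho=\sum_i\partial_i(\rho)\beta_i$ in $\bar R$ for every $\rho\in\Lambda$. For $\rho\in P$ the left hand side is zero. It follows that $\m^c\beta_1\subseteq\m^{b+c+1}$.

Thus the ideal $\{x\in\gr R\mid(\gr R)_{\ge c}\,x=0\}$ contains a nonzero element of degree $b$, and $b$ can be arbitrarily large. But this ideal is a finitely generated left module over the finite ring $\gr R/(\gr R)_{\ge c}$, a contradiction.
\end{proof}

\begin{lemma}\label{L:control}
There is a subgroup $U$ of index $p$ in $G$ such that $P=(P\cap\Fp[[U]])\Lambda$.
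\end{lemma}
\begin{proof}
The right $Q$-module $MQ\subseteq Q^d$ has finite length. Left multiplication by a regular element of $R$ is an injective endomorphism of it, and hence is bijective. So $MQ$ is a $Q$-subbimodule.

If $MQ=Q^d$, then, clearing denominators, we find that $M$ meets each of the $d$ summands $R$ in a nonzero ideal. These ideals are open, which contradicts Lemma \ref{L:codim}. So $MQ\ne Q^d$. As $Q$ is a simple bimodule with endomorphism ring $C$, there are $z_1,\dots,z_d\in C$, not all zero, such that
\[\sum_iz_i\partial_i(\rho)=0\text{ in }Q\qquad\text{for all }\rho\in P.\]
By Lemma \ref{L:center} the $z_i$ lie in a finite subfield $C_0\subseteq C$, say of order $p^m$. Multiplying them by a suitable element of $C_0$, we may assume that their traces $\Tr(z_i)\in\Fp$ are not all zero.

The map $\sum z_i\partial_i$ induces a derivation $R\to Q$, which extends to a derivation $\delta$ of $Q$. Every element of $C_0$ is a $p$-th power in $C_0$, so $\delta(C_0)=0$. Let $\pi:C_0\otimes\Lambda\to Q$ be the natural homomorphism and let $\tilde\delta=\sum z_i\otimes\partial_i$. Then $\pi\tilde\delta=\delta\pi$, so $\ker\pi$ is invariant under $\tilde\delta$, and hence under
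\[\sum_{j=0}^{m-1}\tilde\delta^{\,p^j}=1\otimes\partial,\qquad\text{where }\partial=\sum_i\Tr(z_i)\partial_i.\]
Therefore $\partial(P)\subseteq P$.

We have $\partial(g)=\alpha(g)g$ for a nonzero homomorphism $\alpha:G\to\Fp$. Let $U=\ker\alpha$ and $x\in G\setminus U$. The eigenspaces of $\partial$ in $\Lambda$ are $\Fp[[U]]x^j$, $0\le j<p$. The ideal $P$ is the sum of its intersections with them, which proves the lemma.
\end{proof}

\begin{proposition}\label{P:perm}
There is an infinite chain of open subgroups $G=U_0>U_1>\cdots$ such that $P\subseteq I(U_j)\Lambda$ for all $j$.
\end{proposition}
\begin{proof}
Let $U_1=U$ be the subgroup of Lemma \ref{L:control}. Put $P_U=P\cap\Fp[[U]]$ and $R_U=\Fp[[U]]/P_U$, and let $\m_U$ be the maximal ideal of $R_U$. Then $R=\bigoplus_{j<p}R_Ux^j$, so $R_U$ is infinite.

From $I^p\subseteq I(U)\Lambda$ we get $\m^{pn}\cap R_U\subseteq\m_U^nR\cap R_U=\m_U^n$. Since $\gamma_n(U)\le\gamma_n(G)$, condition \eqref{super} holds for $U$ and $R_U$. It then holds also for a just infinite quotient $\Fp[[U]]/P_1$ of $R_U$. We have $P\subseteq P_1\Lambda$, and $U$ satisfies \eqref{star}.

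So the argument can be repeated. It gives subgroups $U_j$ and proper ideals $P_j$ of $\Fp[[U_j]]$ with $P\subseteq P_j\Lambda\subseteq I(U_j)\Lambda$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S:end}

Let $G$ be a just infinite pro-$p$ group with a probabilistic identity. A representation of $G$ with infinite image is faithful, so we may assume \eqref{star}. A pro-$p$ group of finite rank is linear over $\Zp$ \cite[Theorem 7.19]{DDMS}. Hence it is enough to prove that $G$ has finite rank.

Let $R=\Lambda/P$ and $H$ be as in Section \ref{S:lin}. By Proposition \ref{P:central} we can apply Proposition \ref{P:perm}. Let $K=\bigcap_jU_j$. This subgroup has infinite index in $G$.

\begin{lemma}\label{L:back}
If $N\le H$ is an open normal subgroup of $G$, then $[N,H]\le\Phi(N)(N\cap K)$.
\end{lemma}
\begin{proof}
Let $x\in[N,H]$. By \eqref{cent} we have $x-1\in\Lambda I(N)^2+P$. Consider the permutation module $V=\Lambda/I(U_j)\Lambda$ and the trivial coset $\omega\in V$. Since $\omega P=0$, we get $\omega(x-1)\in VI(N)^2$. The span $V_0$ of the orbit $\omega N$ is a direct summand of the $N$-module $V$, so $\omega(x-1)\in V_0I(N)^2$.

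The module $V_0$ maps onto the group algebra of the elementary abelian group $A=N/\Phi(N)(N\cap U_j)$, with $\omega\mapsto1$. Since $A\cap(1+I(A)^2)=1$, we conclude that $x\in\Phi(N)(N\cap U_j)$. This holds for all $j$, and the lemma follows by compactness.
\end{proof}

Let $t_1,\dots,t_e$ be coset representatives of $H$ in $G$. For $1\ne k\in H$ let $N_k$ be the normal closure of $k$ in $G$. It is generated by $k^{t_1},\dots,k^{t_e}$ and $[N_k,H]$. The Frattini subgroup can be omitted from a generating set, so Lemma \ref{L:back} gives
\begin{equation}\label{gen}
N_k=\langle k^{t_1},\dots,k^{t_e},\,N_k\cap K\rangle.
\end{equation}
Put
\[B_k=[N_k,N_k](N_k\cap K),\qquad D_k=\bigcap_{g\in G}B_k^g,\qquad C_k=C_G(N_k/D_k).\]
The group $N_k/D_k$ is finite and abelian, and $C_k$ is an open normal subgroup of $G$.

\begin{lemma}\label{L:rank}
The ranks of the groups $G/C_k$ are bounded.
\end{lemma}
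\begin{proof}
By \eqref{gen} the abelian group $N_k/B_k$ has at most $e$ generators. Suppose that $1\ne a\in N_k$ and that $a^{t_1},\dots,a^{t_e}\in B_k$. Then \eqref{gen}, applied to $a$, shows that $N_a\le B_k$, so $a\in D_k$. Hence $a\mapsto(a^{t_i}B_k)_i$ embeds $N_k/D_k$ in $(N_k/B_k)^e$, and $N_k/D_k$ has rank at most $e^2$.

It remains to recall that the rank of a $p$-group of automorphisms of a finite abelian $p$-group of rank $n$ is bounded in terms of $n$ (P. Hall, see \cite{Ros}).
\end{proof}

\begin{lemma}\label{L:many}
There are infinitely many distinct subgroups $C_k$.
\end{lemma}
\begin{proof}
Otherwise $G_1=H\cap\bigcap_kC_k$ is open. For $g\in G_1$ we have $[k,g]\in B_k$. Hence $[N,G_1]\le[N,N]K$ for every open normal subgroup $N$ of $G$ contained in $H$. Taking $N=\gamma_n(G_1)$, $n\ge2$, we get
\[\gamma_{n+1}(G_1)\le\gamma_{2n}(G_1)K\le\gamma_{n+2}(G_1)K.\]
So $\gamma_3(G_1)\le\bigcap_n\gamma_n(G_1)K=K$. But $\gamma_3(G_1)$ is open, a contradiction.
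\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose a sequence $C^{(1)},C^{(2)},\dots$ of distinct subgroups $C_k$. The groups $G/\gamma_n$ are finite. Passing to a subsequence, we may therefore assume that $L_n=C^{(j)}\gamma_n$ does not depend on $j$ for $j\ge n$. The normal subgroup $L=\bigcap_nL_n$ then satisfies $L\gamma_n=L_n$ for all $n$.

If $L\ne1$, then $L$ contains some $\gamma_n$. For $j>n$ we get $\gamma_n\le C^{(j)}\gamma_{n+1}$, and so $\gamma_n\le C^{(j)}$. This is impossible for infinitely many distinct subgroups. Hence $L=1$ and $C^{(j)}\le\gamma_j$. So every finite quotient of $G$ is a quotient of some $G/C^{(j)}$. By Lemma \ref{L:rank} the group $G$ has finite rank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
There are countably many discrete words. So if the second alternative fails, then some nontrivial discrete word $w$ is a probabilistic identity of $G$, and hence of all quotients of $G$. We may assume that $G$ is just infinite. By Theorem \ref{T1} it is linear.

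We now argue as in \cite{LS}. The solution set of $w=1$ is closed in the Zariski topology of $G^r$, which is Noetherian. Choose in it a minimal Zariski closed subset $Y$ of positive measure. By minimality, distinct left translates of $Y$ meet in null sets, so there are finitely many of them. Hence the stabilizer of $Y$ is open, and $w=1$ holds on a product of cosets of an open subgroup of $G$.

A finitely generated linear group that satisfies a nontrivial identity on cosets of a subgroup of finite index is virtually solvable \cite[\S8]{BG}. Applying this to a dense finitely generated subgroup, we see that $G$ is virtually solvable. Being infinite, $G$ has an open subgroup with infinite abelianization, and this subgroup maps onto $\Zp$.
\end{proof}

For the last two theorems we need the following facts about finite groups that satisfy a fixed nontrivial law of length $l$.
\begin{enumerate}
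\item[(a)] Only finitely many of them are nonabelian simple (G. A. Jones \cite{J}, together with the classification).
\item[(b)] The solvable ones have Fitting height less than $5l$ \cite[Theorem A]{LP}, and all of them have nonsolvable length less than $l$ \cite{FLP}. Hence each has a normal series, of length at most some $n_0=n_0(l)$, whose factors are nilpotent or are direct products of nonabelian simple groups.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T3}]
Passing to the profinite completion, it is enough to prove the following claim: \emph{a finitely generated profinite group $\Gamma$ with a law is finite if all its open subgroups have finite abelianization.}

Let $U$ be an open subgroup of $\Gamma$. The maximal pronilpotent quotient of $U$ involves finitely many primes. By Theorem \ref{T2} its Sylow subgroups are finite, so it is finite. By (a) and finite generation, $U$ has only finitely many open normal subgroups with nonabelian simple quotient. Let $U^*$ be the intersection of these subgroups with the kernel of the maximal pronilpotent quotient. Then $U^*$ is open.

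Put $\Gamma_0=\Gamma$ and $\Gamma_{i+1}=\Gamma_i^*$. By (b) the open subgroup $\Gamma_{n_0}$ has trivial image in every finite quotient of $\Gamma$. So $\Gamma_{n_0}=1$ and $\Gamma$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Suppose that there are such groups $G_n=F/K_n$ with $|G_n|\to\infty$, where $F$ is the free group of rank $d$. Let $K_n(m)$ be the intersection of the subgroups of index at most $m$ in $F$ that contain $K_n$. For each $m$ there are finitely many possibilities for it. Passing to a subsequence, we assume that $K_n(m)=K(m)$ does not depend on $n$ for $n\ge m$.

Every finite continuous quotient of $\Gamma=\varprojlim F/K(m)$ is a quotient of some $G_n$. So $\Gamma$ satisfies the law, and its open subgroups have finite abelianization. By the claim above $\Gamma$ is finite. Thus $K(m)=K_\infty$ is constant for large $m$.

For large $n$ the group $K_\infty/K_n$ is nontrivial, so it has a simple quotient. This quotient is either cyclic of order at most $\phi(|\Gamma|)$, or one of the groups in (a). Hence $F$ has a subgroup of bounded index that contains $K_n$ but not $K_\infty$. For large $n$ this contradicts the definition of $K_\infty$.

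Finally, if groups $G_n$ have Cayley graphs of bounded degree that form a family of expanders, then there is a constant $c$ such that $|H/[H,H]|\le c^{|G_n:H|}$ for all $n$ and all $H\le G_n$ (A. Lubotzky and B. Weiss \cite{LW}). So the first assertion applies.
\end{proof}

\end{document}
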